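\documentclass{siamltex}
\usepackage{amsmath,amssymb}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rm}{\mathbb R}
\newcommand{\Em}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\dg}{^{\rm d}}
\newcommand{\sw}{\mathsf w}
\newcommand{\sms}{\mathsf s}
\newcommand{\sx}{\mathsf x}

\begin{document}

\title{Self-Averaging of One-Step and Iterated Time Reversal for Classical Waves in Random Media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A pulse that is recorded on an array, reversed in time and sent back through a random medium refocuses on its source. Bal and Ryzhik argued formally that in a weakly random medium the mean refocused signal is the source convolved with a solution of the radiative transport equation. We prove this, and prove that the signal is self-averaging, for every symmetric hyperbolic system of constant rank in dimension at least two. This includes acoustic, electromagnetic and elastic waves with arbitrary anisotropy. Convergence holds in mean square, for a single source and any propagation time on the transport scale. The medium is time independent and need not be smooth or Gaussian. We also treat time reversal iterated between two arrays. Every iterate is self-averaging, and the refocusing kernels are generated by a nonlinear transport equation.
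\end{abstract}

\begin{keywords}
Waves in random media, iterated time reversal, self-averaging, radiative transport, free probability.
\end{keywords}

\begin{AMS}
35L40, 35R60, 46L54, 82D30
\end{AMS}

\section{Introduction}

A time reversal mirror records a wave, reverses it, and sends it back into the medium it came from. The returning wave concentrates where it was first emitted. Disorder makes the focal spot tighter, and yet the shape of the spot hardly changes from one sample of the medium to another. This last property, called self-averaging, matters because an experiment has access to only one sample. The procedure may also be repeated, the output of each round serving as the input of the next \cite{PWF}.

Bal and Ryzhik \cite{BR} gave a theory of refocusing for general classical waves. They showed that at high frequency the back-propagated signal converges, along subsequences and weakly in the position of the source, to a convolution
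\begin{equation}\label{conv}
u^B=F*S
\end{equation}
of the source $S$. In a weakly random medium they identified $F$ through the radiative transport equations of \cite{RPK}. That step is formal and concerns only the ensemble average. Self-averaging was left open.

Refocusing and self-averaging have been established in layered media \cite{CF} and in the parabolic approximation \cite{BPZ,BPR,PRS}. For the full acoustic system they were proved in \cite{BKR} when the correlation length is much larger than the wavelength. In the regime of \cite{BR} the two lengths are comparable. There, kinetic limits are known for the Schr\"odinger equation \cite{Spohn,EY,Chen}, for harmonic lattices \cite{LS}, and for the scalar wave equation \cite{Butz}. The results of \cite{Chen,Butz} include self-averaging of the Wigner transform. By polarization, such a result gives a weak form of (\ref{conv}) for the scalar equation it covers. Recently Wu \cite{Wu} derived polarized transport for the ensemble means of a Maxwell field in a dilute Poisson cloud. These proofs rely on the dispersion relation of the model at hand. We know of no rigorous result for general systems, or for iterated time reversal in the transport regime.

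This paper has two main results.
\begin{itemize}
\item[(i)] Formula (\ref{conv}) holds in mean square at every fixed source position, with $F$ given by the matrix transport equation. The array may perform the general processing of \cite{BR}. The only condition on the system is that its symbol have constant rank. Polarization, mode conversion, conical points and points of vanishing curvature on the slowness surface are all allowed.
\item[(ii)] After $n$ further rounds of time reversal, the signal converges in the same sense to a deterministic convolution $F_n*S$. The generating function of the $F_n$ solves a nonlinear transport problem.
\end{itemize}
The kernel $F_n$ is not a convolution power of $F$. The incoherent field left outside the focal spot by one round is refocused by the next. The equation that accounts for this is of Eilenberger type \cite{Eil}. Gaspard and Goetschy \cite{GG} obtained a stationary version for scalar waves by field-theoretic arguments, in order to compute transmission eigenvalues.

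Our proof measures errors with the trace per unit volume. In that norm the propagator is close to a finite product of exponentials, so no summation of diagrams with uniform bounds is needed. The product formula comes from the sewing argument of rough path theory \cite{Davie,FPM}, which was used in free probability in \cite{DS}. A related doubling of time intervals was applied to random Schr\"odinger equations in \cite{BDH}. The frequency cutoff uses the smooth Feshbach map of \cite{BCFS}. That only noncrossing diagrams should survive is classical \cite{Spohn,ALV}. We prove it from the Cauchy--Schwarz inequality and the fact that the slowness surface is compact and algebraic.

Section \ref{sec:set} describes the experiments and states the results. Section \ref{sec:prop} approximates the propagator and computes the limits of its moments. Section \ref{sec:ref} derives the refocusing formulas. The appendix contains a lemma on the slowness surface.

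\section{One-Step and Iterated Time Reversal}\label{sec:set}

\subsection{Waves, Medium and Arrays}

Let $d\ge2$, let $D^1,\dots,D^d$ be Hermitian $m\times m$ matrices, and put $\lambda=\sqrt\eps$. We consider
\begin{equation}\label{sys}
A_\eps(x)\frac{\partial u}{\partial t}+D^j\frac{\partial u}{\partial x^j}=0,\qquad A_\eps(x)=1+\lambda a(x/\eps),\qquad x\in\Rm^d .
\end{equation}
A constant positive definite background $A_0$ is reduced to the identity by the substitution $u\to A_0^{1/2}u$. We make two assumptions.
\begin{itemize}
\item[(A1)] The rank of $L(k)=k_jD^j$ is the same for all real $k\ne0$.
\item[(A2)] The Hermitian matrix field $a$ is measurable, stationary, centered, and bounded by a deterministic constant. For every $n\ge2$, the joint cumulants of its entries at $y_1,\dots,y_{n-1},0$ are integrable over $(\Rm^d)^{n-1}$. For $n=2$ they remain integrable after multiplication by $|y_1|$.
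\end{itemize}
Acoustics, Maxwell's equations and elasticity satisfy (A1) for any anisotropy. Every bounded, centered, stationary field with a finite range of dependence satisfies (A2), including discontinuous composites. As in \cite{BR}, time reversal is a matrix $\Gamma_0$ that commutes with $A_\eps$, anticommutes with the $D^j$, and satisfies $\Gamma_0^2=1$.

The source is $u(0,x)=S((x-x_0)/\eps)$. We use the variables $\xi=(x-x_0)/\eps$ and $s=t/\eps$, write $U(s)$ for the solution operator on $L^2(\Rm^d_\xi;\mathbb C^m)$, and set $T_\eps=T/\eps$. At time $T$ the array replaces $u$ by $\Gamma\chi\,f*(\chi u)$. The real profile $\chi(x)$ and the processing matrix $\Gamma(x)$ are bounded and continuous. The blurring kernel $f$ is a finite scalar measure in $\xi$. The field then propagates for another time $T$ and is multiplied by $\Gamma_0$. Since $\Gamma_0U(s)\Gamma_0=U(-s)$, the result is
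\begin{equation}\label{B}
u^B=B_\eps S,\qquad B_\eps=U(-T_\eps)M_\eps U(T_\eps),\qquad M_\eps=\Gamma_0\Gamma\chi\,\hat f(-i\nabla_\xi)\,\chi ,
\end{equation}
where $\chi$ and $\Gamma$ are evaluated at $x_0+\eps\xi$.

In the iterated experiment a second array multiplies $u^B$ by a bounded continuous scalar window $\mu(x)$ and emits it as a new source. After $n$ repetitions the signal is
\[
u^{(n)}=B_\eps(\mu B_\eps)^nS .
\]

\subsection{Transport Coefficients}

On an open cone of full measure, the distinct eigenvalues $\omega_j(k)=|k|c_j(\hat k)$ of $L(k)$ and their projections $\Pi_j(k)$ are analytic. The index $j=0$ is reserved for $\omega_0=0$. By (A1), the other $|c_j|$ are bounded away from zero. For a matrix function $b(k)$ let $b\dg=\sum_j\Pi_jb\Pi_j$, and call $b$ block diagonal if $b=b\dg$. The block $\Pi_jb\Pi_j$ has frequency $\omega_j(k)$ and group velocity $v_j=\nabla\omega_j$. The operator $v\cdot\nabla_x$ acts on it as $v_j\cdot\nabla_x$.

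The power spectrum is the completely positive map on matrices
\[
\hat R(q)[c]=(2\pi)^{-d}\int e^{-iq\cdot y}\,\Em\{a(y)\,c\,a(0)\}\,dy .
\]
By (A2) it is integrable in $q$, and bounded together with its gradient. For block diagonal $b$ define
\begin{align}
\sigma b(k)&=2\pi\sum_{i,j\neq0}\omega_i(k)^2\int\Pi_i(k)\hat R(k-p)[b(p)\Pi_j(p)]\Pi_i(k)\,\delta(\omega_i(k)-\omega_j(p))\,dp,\label{sigma}\\
\Lambda(k)&=\sum_{i\ne0,\;j}\omega_i(k)^2\ {\rm p.v.}\!\int\frac{\Pi_i(k)\hat R(k-p)[\Pi_j(p)]\Pi_i(k)}{\omega_i(k)-\omega_j(p)}\,dp,\label{Lambda}
\end{align}
and set $\Sigma=\sigma1$. These operations do not mix frequencies, and they are bounded on compact sets of frequencies. The equations below are understood in integral form along characteristics. The array enters them through
\[
\beta(x,k)=\chi(x)^2\hat f(k)\,(\Gamma_0\Gamma(x))\dg .
\]

\subsection{Refocusing Kernels}

We write $u_\eps\Rightarrow u$ if $\Em\int_{|\xi|<r}|u_\eps-u|^2d\xi\to0$ as $\eps\to0$ for every $r$.

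\begin{theorem}\label{th1}
Assume (A1) and (A2). Let $g$ be the block diagonal solution of
\begin{equation}\label{rte}
\partial_tg=v\cdot\nabla_xg+i[\Lambda,g]+\sigma g-\tfrac12(\Sigma g+g\Sigma),\qquad g(0)=\beta .
\end{equation}
For every $T>0$, $x_0\in\Rm^d$ and $S\in L^2$,
\[
u^B\Rightarrow F*S,\qquad \hat F(k)=g(T,x_0,k).
\]
\end{theorem}

For acoustic waves the propagating blocks have rank one and the commutator vanishes. If only the compressibility fluctuates, with relative power spectrum $\hat R_0$, the cross section in (\ref{sigma}) is $\frac\pi2c_0^2|k|^2\hat R_0(k-p)$. Thus (\ref{rte}) is the equation predicted in \cite{BR}.

The iterated experiment is described by a $2\times2$ matrix $P(t,x,k;z)$ whose entries are block diagonal. It solves
\begin{equation}\label{eil}
\partial_tP+v\cdot\nabla_xP+i[\Lambda,P]+\big[\sigma P-\tfrac12\Sigma,\;P\big]=0,\qquad 0\le t\le T,
\end{equation}
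where $\sigma$ acts entry by entry, with the conditions
\begin{equation}\label{bc}
\begin{aligned}
&P_{11}=1+z\mu P_{21},\quad P_{12}=-z\mu P_{11},\quad P_{22}=-z\mu P_{21}&&\text{at }t=0,\\
&P_{21}=\beta P_{11}&&\text{at }t=T.
\end{aligned}
\end{equation}
This problem has exactly one power series solution $P=\sum_nz^nP^{(n)}$ with
\[
P^{(0)}(t)=\begin{pmatrix}1&0\\ g(T-t)&0\end{pmatrix}.
\]
Indeed, the equation of order zero reduces to (\ref{rte}). For $n\ge1$ the equation for $P^{(n)}$ is linear, with sources of lower order. Since $P^{(0)}$ is lower triangular, one can solve it forward for $P^{(n)}_{12}$, then forward for the diagonal entries, and then backward for $P_{21}^{(n)}$.

\begin{theorem}\label{th2}
Under the same assumptions, $u^{(n)}-\Em u^{(n)}\Rightarrow0$ for every $n$. If $\Gamma=\Gamma_0$, then
\[
u^{(n)}\Rightarrow F_n*S,\qquad \hat F_n(k)=P^{(n)}_{21}(0,x_0,k),
\]
and $|\hat F_n|\le\|\beta\|_\infty^{n+1}\|\mu\|_\infty^n$.
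\end{theorem}

As an illustration take $\mu=1$, $f=\delta$ and $\Gamma=\Gamma_0$. Then $B_\eps^{n+1}$ is the one-step operator with $\chi^{2n+2}$ in place of $\chi^2$. Hence $\hat F_n$ is obtained by solving (\ref{rte}) with data $\chi^{2n+2}$, and it differs in general from $\hat F^{n+1}$. In this case the nonlinear terms of (\ref{eil}) cancel, and $P_{21}(T-t)$ solves (\ref{rte}) with data $\beta/(1-z\beta)$.

Theorem \ref{th2} determines every continuous function of the time reversal operator. An example is the regularized inverse filter $\Psi(\zeta)=\zeta/(\zeta+\alpha)$ with $\alpha>0$.

\begin{corollary}\label{cor}
Let $f=\delta$, $\Gamma=\Gamma_0$, $\mu=\chi_0^2$ with $\chi_0$ real and continuous, and $\mathcal T_\eps=\chi_0B_\eps\chi_0$. For almost every $k$ there is a positive matrix measure $\mathsf m_k$ on $[0,\|\chi_0\|_\infty^2\|\chi\|_\infty^2]$ with total mass $1$ and moments $\int\zeta^{n+1}d\mathsf m_k=\mu(x_0)\hat F_n(k)$. For every continuous $\Psi$, we have $\Psi(\mathcal T_\eps)S\Rightarrow F_\Psi*S$ with $\hat F_\Psi(k)=\int\Psi\,d\mathsf m_k$.
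\end{corollary}

\section{Theory of Propagation in Weakly Random Media}\label{sec:prop}

By stationarity we may take $x_0=0$. We identify Fourier multipliers with their symbols and put $H=L(-i\nabla_\xi)$. Then (\ref{sys}) reads $(1+\lambda a)i\partial_su=Hu$. Unless stated otherwise, $O(\cdot)$ refers to the operator norm, uniformly over the realizations. A \emph{band} is a set $\mathcal A=\{r^{-1}\le|k|\le r\}$.

\subsection{Stationary Operators}

Let $\mathcal M$ be the von Neumann algebra of bounded random operators that are covariant under translations. It contains $a$, $U(s)$ and all bounded multipliers. For $Z\in\mathcal M$ the mean $\Em Z$ is a multiplier. The trace per unit volume
\[
\tau(Z)=(2\pi)^{-d}\int{\rm tr}\,\Em Z(k)\,dk
\]
is a normal semifinite trace on $\mathcal M$ \cite{BGKS}. The norms $\|Z\|_p=\tau(|Z|^p)^{1/p}$ therefore obey H\"older's inequality \cite{FK}. Since $\Em Z^*Z$ is a multiplier,
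\begin{equation}\label{vec}
\Em\|Z\psi\|_{L^2}^2\le\|\hat\psi\|_\infty^2\|Z\|_2^2 .
\end{equation}
Let $e_\eta$ be multiplication by $e^{i\eps\eta\cdot\xi}$. The map $Z\mapsto Z^\eta=e_\eta^*Ze_\eta$ preserves $\mathcal M$ and $\tau$, and it replaces $k$ by $k+\eps\eta$ in multipliers. We put $\|e_\eta Z\|_p=\|Z\|_p$. Then (\ref{vec}) and H\"older's inequality extend to products of such operators.

Expectations are computed by the cumulant expansion. For bounded, compactly supported multipliers $b_l$, the symbol of $\Em[b_nab_{n-1}\cdots ab_0]$ at $k_0$ is a sum over the partitions of $\{1,\dots,n\}$ without singletons. Each term is an integral over wave vectors $k_l$ whose transfers $k_l-k_{l-1}$ add up to zero in every block. A block contributes the Fourier transform of a cumulant, which is bounded by (A2). The formula is immediate for smooth $b_l$ and extends by bounded convergence.

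We write $Z(s)=e^{isH}Ze^{-isH}$.

\begin{lemma}\label{var}
{\rm(a)} Let $Z$ be a superposition of products $b_2ab_1ab_0$, so that its Fourier kernel is $\int\Phi(k_2,k_1,k_0)\hat a(k_2-k_1)\hat a(k_1-k_0)dk_1$ for some tensor $\Phi$. If $\Phi$ is supported in a ball of radius $r$, then $\|Z-\Em Z\|_2^2\le C_r\int|\Phi|^2$.

{\rm(b)} Let $Z=b_2ab_1ab_0$, where the $b_l$ are bounded and $b_0=b_0\one_J(H)$ for a compact set $J\not\ni0$. Then $\ell^{-1}\int_0^\ell Z(s)ds\to(\Em Z)\dg$ in $\|\cdot\|_2$ as $\ell\to\infty$.
\end{lemma}

\begin{proof}
Three partitions contribute to $\|Z-\Em Z\|_2^2$. Each is bounded by $C\int|\Phi(k_2,k_1,k_0)||\Phi(k_2,k_1',k_0)|$, where $k_1'=k_1$, or $k_1'=k_0+k_2-k_1$, or $k_1'$ is integrated over the ball. The Cauchy--Schwarz inequality gives (a).

In (b), $\|b_0\|_2$ is finite by (A1). Since $\tau$ is normal, restricting $b_1$ and $b_2$ to large balls changes $Z$ arbitrarily little in $\|\cdot\|_2$. The time average multiplies each block of $\Phi$ by a bounded factor that tends to zero unless $\omega_i(k_2)=\omega_j(k_0)\in J$. This is a null set by homogeneity, so (a) disposes of $Z-\Em Z$. In $\Em Z$ the average removes the off-diagonal blocks.
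\end{proof}

\subsection{Frequency Cutoff}

The generator $\mathcal H=(1+\lambda a)^{-1}H$ is self-adjoint for the energy inner product. The resolvent identity and the Helffer--Sj\"ostrand formula give
\begin{equation}\label{HS}
\varphi(\mathcal H)=\varphi(H)+O(\lambda),\qquad\varphi\in C_c^\infty(\Rm).
\end{equation}
Moreover $U(s)\Pi_0=\Pi_0$. By (A1), it follows that for every band $\mathcal A$ there is a band $\mathcal A'$ such that, uniformly in $s$,
\begin{equation}\label{band}
U(s)\one_{\mathcal A}=\one_{\mathcal A'}U(s)\one_{\mathcal A}+O(\lambda).
\end{equation}

Fix a band $\mathcal A$. Choose real functions $\varphi,\tilde\varphi,\rho\in C_c^\infty(\Rm\setminus\{0\})$ as follows. The function $\varphi$ equals one on the nonzero eigenvalues of $L(k)$ for $k\in\mathcal A$, and each of the others equals one near the support of the preceding one. Let $J\not\ni0$ be a union of two compact intervals containing ${\rm supp}\,\rho$ in its interior. The projection $Q=\one_J(H)$ has finite trace. We write $\rho$ for $\rho(H)$ and set
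\[
a_\rho=\rho a\rho,\qquad V=-\tfrac12(a_\rho H+Ha_\rho).
\]

The modes removed by $\rho$ produce a frequency shift. To describe it, let
\[
G(\omega)=\tilde\varphi(\omega)\,\omega\,(1-\rho^2)(H-\omega)^{-1},\qquad \omega G(\omega)=\int\check G(r)e^{ir\omega}dr .
\]
The function $G$ is smooth and compactly supported with values in bounded multipliers, so $\check G$ decays rapidly. Define
\[
Z_1=\int a\check G(r)a\rho\,e^{irH}dr,\qquad\Lambda_1=-(\Em Z_1)\dg .
\]
The multiplier $\Lambda_1$ is bounded and Hermitian. Its block of frequency $\omega$ is that of $\tilde\varphi(\omega)\omega^2\,\Em[a(1-\rho^2)(\omega-H)^{-1}a]$. Finally let
\[
K=H+\lambda V+\eps Z_2,\qquad Z_2=\Lambda_1+\tfrac38(a_\rho^2H+Ha_\rho^2)+\tfrac14a_\rho Ha_\rho .
\]

\begin{lemma}\label{cut}
We have $\|(U(T_\eps)-e^{-iT_\eps K})\varphi(H)\|_2\to0$ as $\eps\to0$.
\end{lemma}

\begin{proof}
Let $\mathcal K=(1+\lambda a_\rho)^{-1}(H+\eps\Lambda_1)$ and $u_1(s)=e^{-is\mathcal K}\varphi(\mathcal K)$. Conjugation by $(1+\lambda a_\rho)^{1/2}$ turns $\mathcal K$ into a self-adjoint operator equal to $K+O(\lambda^3)$. Hence $u_1(s)=e^{-isK}\varphi(H)+O(\lambda)$ for $0\le s\le T_\eps$. Also $u_1=u_1Q$. All errors below carry this factor $Q$, so bounds in operator norm imply bounds in $\|\cdot\|_2$.

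Write $\varpi=i\partial_s$. The time frequencies of $u_1$ lie in ${\rm supp}\,\varphi$, and $(H-\varpi)u_1=\lambda a_\rho\varpi u_1-\eps\Lambda_1u_1$. Set
\[
u_2=\rho u_1+\lambda G(\varpi)a\rho u_1=u_1+O(\lambda).
\]
The terms of order $\lambda$ cancel in the following computation:
\[
\big(H-(1+\lambda a)\varpi\big)u_2=-\eps\Lambda_1u_1-\eps a\,\varpi G(\varpi)a\rho u_1=-\eps Zu_1+O(\lambda^3),\qquad Z=\Lambda_1+Z_1 .
\]
The last step uses $u_1(s-r)=(e^{irH}+O(\lambda|r|))u_1(s)$. By Duhamel's formula, it remains to show that $\eps\int_0^{T_\eps}U(-s)Zu_1(s)ds\to0$ in $\|\cdot\|_2$.

Cut the integral into intervals of fixed length $\ell$. The group property bounds its norm by
\[
C\Big\|\frac1\ell\int_0^\ell U(-s)Ze^{-is\mathcal K}ds\Big\|_2+C\eps\ell .
\]
For fixed $s$, (\ref{HS}) gives $\|(U(-s)-e^{isH})Z\|_2\to0$, because $Z$ can be approximated in $\|\cdot\|_2$ by $\varphi_1(H)Z$ with $\varphi_1\in C_c^\infty$. So the bound converges to $C\|\ell^{-1}\int_0^\ell Z(s)ds\|_2$. This tends to zero as $\ell\to\infty$ by Lemma \ref{var}(b) and the choice of $\Lambda_1$.
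\end{proof}

\subsection{Product Formula}

For an interval $I\subset[0,T]$ define the self-adjoint increment
\[
X_I=\lambda\int_{I/\eps}V(s)\,ds .
\]
Let $N$ be a power of two and $h=T/N$. Put $I_j=[(j-1)h,jh]$ and $X_j=X_{I_j}$.

\begin{proposition}\label{prod}
There is a bounded, Hermitian, block diagonal multiplier $\Lambda'=Q\Lambda'$, equal to $\Lambda$ at the frequencies in ${\rm supp}\,\varphi$, such that the unitary operator
\[
W=e^{-i(X_N+h\Lambda')}\cdots e^{-i(X_1+h\Lambda')}
\]
satisfies
\[
\lim_{N\to\infty}\limsup_{\eps\to0}\big\|\big(U(T_\eps)-e^{-iT_\eps H}W\big)\one_{\mathcal A}\big\|_2=0 .
\]
\end{proposition}

\begin{proof}
Both evolutions fix the range of $\Pi_0$. By Lemma \ref{cut}, it suffices to compare $W$ with $\mathcal U(T)$, where $\mathcal U(t)=e^{itH/\eps}e^{-itK/\eps}$. Both are the identity off the range of $Q$, so we work in the algebra $Q\mathcal MQ$, which has finite trace. With $\sx(t)=-i\lambda^{-1}V(t/\eps)$ we have $\dot{\mathcal U}=(\sx(t)-iZ_2(t/\eps))\mathcal U$. The first two terms of the Magnus expansion on $I$ are the skew-adjoint operators
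\[
\sx_I=\int_I\sx(t)dt=-iX_I,\qquad Y_I=\frac12\iint_{t'<t,\ t,t'\in I}[\sx(t),\sx(t')]\,dt\,dt'-i\int_IZ_2(t/\eps)dt .
\]
If $I$ consists of an earlier half $I_-$ and a later half $I_+$, then
\begin{equation}\label{chen}
\sx_I=\sx_{I_+}+\sx_{I_-},\qquad Y_I=Y_{I_+}+Y_{I_-}+\tfrac12[\sx_{I_+},\sx_{I_-}].
\end{equation}

\emph{Step 1: estimates.} For a bounded scalar function $\kappa$ on $[0,T]^2$, let $Z_\kappa=\iint\kappa(t,t')\sx(t)\sx(t')dtdt'$. The blocks of its tensor $\Phi$ are bounded by
\[
C\eps^{-1}\big|\hat\kappa\big((\omega_1-\omega_2)/\eps,\,(\omega_0-\omega_1)/\eps\big)\big|,
\]
where here $\omega_l\in J$ is a frequency of $k_l$. In polar coordinates, each frequency has a bounded density on $J$. So Lemma \ref{var}(a) and Plancherel's theorem give
\begin{equation}\label{fluct}
\|Z_\kappa-\Em Z_\kappa\|_2\le C\|\kappa\|_{L^2}.
\end{equation}

For the mean, write $\Em[V(s)V(s')]=e^{isH}\mathsf C(s-s')e^{-is'H}$ with $\mathsf C(r)=\Em[Ve^{-irH}V]$. Parametrize the intermediate wave vector as $p=\omega'\hat p/c_j(\hat p)$. The projections depend only on $\hat p$, and $\hat R$ is $C^1$. Hence $\mathsf C(r,k)$ is the Fourier transform in $\omega'$ of a function supported in $J$ and bounded in $C^1$, uniformly in $k$. Therefore $\sup_k\int|\mathsf C(r,k)|dr<\infty$. It follows that $\|\Em Z_\kappa\|\le C|I|$ when $|\kappa|\le\one_{I\times I}$. Since $\|\sx_I\|_4^2=\|\sx_I^2\|_2$, we obtain, for all $I$ and all small $\eps$,
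\begin{equation}\label{rough}
\|\sx_I\|_4\le C|I|^{1/2},\qquad\|Y_I\|_2\le C|I| .
\end{equation}

By dominated convergence and the Riemann--Lebesgue lemma, the mean of the double integral in $Y_I$ converges to the skew-adjoint part of $-|I|(\int_0^\infty e^{irH}\mathsf C(r)dr)\dg$. This part is $-i|I|\Lambda_2$, where the block of $\Lambda_2$ of frequency $\omega$ is that of ${\rm p.v.}\,\Em[V(\omega-H)^{-1}V]$. Put $\Lambda'=(\Em Z_2)\dg+\Lambda_2$. The identity
\[
(3\omega+\omega')+\frac{(\omega+\omega')^2}{\omega-\omega'}=\frac{4\omega^2}{\omega-\omega'}
\]
shows that the block of $\Lambda'$ of frequency $\omega$ is that of $\Lambda_1+\omega^2\,{\rm p.v.}\,\Em[a_\rho(\omega-H)^{-1}a_\rho]$. This equals (\ref{Lambda}) where $\tilde\varphi(\omega)=1$.

Now apply Lemma \ref{var}(b) to $Z_2-\Lambda_1$, and apply (\ref{fluct}) with $\kappa$ supported in the union of the squares $I_j\times I_j$. For every dyadic interval $I$ with $|I|\ge h$ we get
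\begin{equation}\label{area}
\limsup_{\eps\to0}\Big\|\sum_{I_j\subset I}(Y_{I_j}+ih\Lambda')\Big\|_2\le C\sqrt{h|I|}.
\end{equation}

\emph{Step 2: sewing.} Let $W_I=\exp(\sx_I+Y_I)$. All the exponentials involved are unitary. Duhamel's formula, H\"older's inequality and (\ref{rough}) thus give
\[
\|W_I-1-\sx_I\|_2\le C|I|,\qquad\|W_I-1-\sx_I-Y_I-\tfrac12\sx_I^2\|_1\le C|I|^{3/2}.
\]
Insert these in $W_{I_+}W_{I_-}=W_{I_+}+W_{I_-}-1+(W_{I_+}-1)(W_{I_-}-1)$ and use (\ref{chen}). This yields
\[
\|W_{I_+}W_{I_-}-W_I\|_1\le C|I|^{3/2}.
\]
Let $\mathcal W_l$ be the time-ordered product of the $W_I$ over the $2^l$ dyadic intervals of level $l$. Telescoping gives $\|\mathcal W_{l+1}-\mathcal W_l\|_1\le C2^{-l/2}$. For fixed $\eps$, each $W_I$ differs from the exact propagator on $I$ by $O_\eps(|I|^2)$, so $\mathcal W_l\to\mathcal U(T)$. Hence $\|\mathcal U(T)-\mathcal W_l\|_1\le C2^{-l/2}$, uniformly in $\eps$.

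\emph{Step 3: comparison.} For $|I|\ge h$ put
\[
Y_I^N=Y_I-\sum_{I_j\subset I}(Y_{I_j}+ih\Lambda').
\]
The pair $(\sx_I,Y^N_I)$ also satisfies (\ref{chen}) and (\ref{rough}), with constants independent of $N$. Its product at the finest level is $W$. By Step 2, $W$ is within $C2^{-l/2}$ of the corresponding product of level $l$. That product differs from $\mathcal W_l$ by at most $\sum_I\|Y_I-Y_I^N\|_1$. With (\ref{area}) we find
\[
\limsup_{\eps\to0}\|\mathcal U(T)-W\|_1\le C2^{-l/2}+C2^{l/2}N^{-1/2}.
\]
Let $N\to\infty$ and then $l\to\infty$. The result follows from $\|\mathcal U(T)-W\|_2^2\le2\|\mathcal U(T)-W\|_1$.
\end{proof}

\subsection{Moments of the Increments}

In this subsection $N$ is fixed. A \emph{slow operator} is a sum $b^\eps=\sum_\eta e_\eta b^\eps_\eta$ over a fixed finite set of $\eta$, where the $b_\eta^\eps$ are deterministic multipliers, bounded uniformly in $\eps$. It \emph{has symbol} $b(x,k)=\sum_\eta e^{i\eta\cdot x}b_\eta(k)$ if $b^\eps_\eta\to b_\eta$ locally in measure. In that case $b^\eps$ converges strongly to the multiplier $b(0,\cdot)$. The symbol of a product is the product of the symbols.

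Let $\mathcal C$ be the $C^*$-algebra obtained by closing the block diagonal symbols in the supremum norm. Free transport acts on $\mathcal C$ by the automorphisms $\theta_tb(x,k)=b(x+tv(k),k)$, taken block by block. Let $\sigma'$ be $\sigma$ multiplied by $\rho(\omega)^4$ at frequency $\omega$, and set
\[
\sigma_j=\int_{I_j}\theta_t\sigma'\theta_{-t}\,dt .
\]
These are completely positive maps on $\mathcal C$ of norm at most $Ch$.

We use the operator-valued semicircular system associated with such maps \cite{Spe,Shl}. It consists of a $C^*$-algebra containing $\mathcal C$, a conditional expectation $E$ onto $\mathcal C$, and self-adjoint elements $\sms_1,\dots,\sms_N$ with $\|\sms_j\|\le2\|\sigma_j1\|^{1/2}\le Ch^{1/2}$. Their moments obey the following Wick rule. For $b_l\in\mathcal C$, the moment $E[b_n\sms_{j_n}\cdots b_1\sms_{j_1}b_0]$ is a sum over noncrossing pairings. Each pairing is evaluated by repeatedly replacing an innermost pair $\sms_ib\,\sms_j$ with $\delta_{ij}\sigma_jb$. We put
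\[
\sw_j=e^{-i(\sms_j+h\Lambda')},\qquad\sw=\sw_N\cdots\sw_1 .
\]

\begin{proposition}\label{mom}
Let $w$ be a fixed product of slow operators and of factors $X_j$, $W$, $W^*$.

{\rm(a)} If $\hat\phi$ and $\hat\psi$ are bounded and compactly supported, the variance of $\langle\phi,w\psi\rangle$ tends to zero as $\eps\to0$.

{\rm(b)} If the slow factors have symbols, so does $\Em w$. If these symbols are block diagonal, the symbol of $\Em w$ is obtained by applying $E$ to their product with $\sms_j,\sw,\sw^*$ in place of $X_j,W,W^*$.
\end{proposition}

\begin{proof}
In Steps 1--4 we assume that $W$ and $W^*$ do not occur. Expanding, we may also assume that each slow factor has a single $\eta$.

\emph{Step 1: the vertex bound.} Move all the $e_\eta$ to the left, which turns each $X_j$ into some $X_j^\eta$. Let $\Delta(k,p)$ be the distance between ${\rm spec}\,L(k)\cap J$ and ${\rm spec}\,L(p)\cap J$, taken infinite if either set is empty. The Fourier kernel of $X_j^\eta$ is $\hat a(k-p)$ times a tensor bounded by $C\gamma(k,p)$, where
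\[
\gamma(k,p)=\gamma(p,k)=\frac{\lambda}{\eps+\Delta(k,p)} .
\]
For given $k$ and branches $i,j$, use the coordinates $(\hat p,\nu)$ defined by
\begin{equation}\label{param}
p=\frac{\omega_i(k)+\eps\nu}{c_j(\hat p)}\,\hat p .
\end{equation}
In these coordinates $\gamma^2dp\le C\sum_{i,j}(1+\nu^2)^{-1}d\nu\,d\hat p$, and $|\nu|\le C/\eps$ on the support of $\gamma$. Thus
\begin{equation}\label{gam}
\gamma\le\lambda^{-1},\qquad\int\gamma\,dp\le C\lambda|\log\eps|,\qquad\int\gamma^2dp\le C,\qquad\int_{\Delta>\lambda}\gamma^2dp\le C\lambda .
\end{equation}

We expand $\Em w$ and $\Em[\langle\phi,w\psi\rangle\langle\psi,w^*\phi\rangle]$ in cumulants. The first is represented by one line of vertices and the second by two lines. We order the vertices along the first line and then along the second. The initial and final wave vectors of each line range over a bounded set. For one line, we integrate over the initial wave vector in order to estimate the $L^1$ norm of the symbol. A partition contributes at most $C\int\prod\gamma$, with one factor for each vertex. The variance is the sum over the partitions in which some block meets both lines.

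\emph{Step 2: large blocks.} Consider a partition of $n$ vertices into $n'$ blocks. The wave vector after a vertex is a free variable unless that vertex is the last of its block. Bound $\gamma$ by $\lambda^{-1}$ at the last vertices and integrate the free variables in decreasing order. The result is at most $C\lambda^{n-2n'}|\log\eps|^n$. This tends to zero unless every block is a pair.

\emph{Step 3: bad pairings.} Call a pairing bad if two pairs cross or some pair joins the two lines. Each pair has an opening and a closing vertex. Let $\gamma_+$ and $\gamma_-$ be the products of $\gamma^2$ over the opening and the closing vertices, so that $\prod\gamma=\sqrt{\gamma_+\gamma_-}$. Integrating as in Step 2 gives $\int\gamma_+\le C$. Reading the diagram backward, a change of variables with unit Jacobian, gives $\int\gamma_-\le C$. For one line, both bounds also hold at fixed initial wave vector.

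In a bad pairing there is a first closing vertex $l$ that does not close the most recent pair still open on its own line. Let $\mathcal G$ be the set where $\Delta\le\lambda$ at this vertex. The Cauchy--Schwarz inequality gives
\[
\int\sqrt{\gamma_+\gamma_-}\le C\Big(\int_{\mathcal G}\gamma_+\Big)^{1/2}+C\Big(\int_{\mathcal G^c}\gamma_-\Big)^{1/2}.
\]
The last integral is $O(\lambda)$ by (\ref{gam}). We show that the first tends to zero.

Integrate out the pairs opened after $l$. Before $l$, each closing vertex returns the wave vector to the value it had before the matching opening vertex. So the pairs closed before $l$ can be integrated out as well. What remains on each line is a chain $p_0,p_1,\dots$ through the pairs that are still open, with weight $\prod\gamma(p_{t-1},p_t)^2$. Let $p_*$ be the end of the chain on the line of $l$. The vertex $l$ sends $p_*$ to
\[
p_{**}=p_*-(p_i-p_{i-1}),
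\]
where $(p_{i-1},p_i)$ is a link of this chain other than its last, or a link of the other chain.

Since $\gamma$ is symmetric, we may take $p_i$ as the root of its chain. If there is a second chain, its initial point is its root. The roots carry Lebesgue measure on a bounded set, and we parametrize the other points successively by (\ref{param}). The weight is then dominated by a finite measure independent of $\eps$. For fixed parameters, each nonroot point converges to a point of some shell $\omega\mathcal Z$. Here $\omega$ is a frequency of the point's predecessor and
\[
\mathcal Z=\{p:\det(1-L(p))=0\}
\]
is the slowness surface. By dominated convergence, it suffices to show that in almost every limiting configuration $L(p_*)$ and $L(p_{**})$ have no common nonzero eigenvalue.

Fix $p_i$ and $p_*$. The point $p_{i-1}$ lies on a shell $\omega\mathcal Z$, with a law that is absolutely continuous with respect to surface measure. A common eigenvalue $\omega'$ is one of the finitely many eigenvalues of $L(p_*)$, and it forces
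\[
p_{i-1}\in\omega\mathcal Z\cap(\omega'\mathcal Z+p_i-p_*).
\]
By Lemma \ref{geo} in the appendix, this event is null unless $p_i-p_*$ lies in a fixed finite union of lines $\mathcal E$. That event is null too. Indeed, given $p_i$ and the points between them, $p_*$ is either spread over a shell, which meets $p_i-\mathcal E$ in a finite set, or it is a second root. So bad pairings vanish in the limit. This proves (a), and shows that only noncrossing pairings contribute to (b).

\emph{Step 4: one contraction.} A noncrossing pairing is evaluated by iterating the maps $b^\eps\mapsto\Em[X_Ib^\eps X_{I'}]$. We have $\Em[X_Ie_\eta bX_{I'}]=e_\eta\Em[X_I^\eta bX_{I'}]$. The map $b\mapsto\Em[X_I^\eta bX_{I'}]$ is dominated by the kernel $C\gamma^2$, so it is uniformly bounded on $L^1$ and on $L^\infty$. To find its limit we may therefore assume that $b$ is independent of $\eps$ and continuous along rays.

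With $\hat\one_I(\nu)=\int_Ie^{it\nu}dt$, the $(i,j)$ block of $\Em[X_I^\eta bX_{I'}](k)$ is the sum over $i',j'$ of
\[
\int\Pi_i(k+\eps\eta)\hat R(k-p)\big[\Pi_{i'}(p+\eps\eta)b(p)\Pi_{j'}(p)\big]\Pi_j(k)\;m_\eps\,\hat\one_I(\nu')\hat\one_{I'}(\nu)\,\frac{dp}{\eps}.
\]
Here $\eps\nu=\omega_{j'}(p)-\omega_j(k)$ and $\eps\nu'=\omega_i(k+\eps\eta)-\omega_{i'}(p+\eps\eta)$. The factor $m_\eps$ is the product over the two vertices of $\frac12(\omega+\omega')\rho(\omega)\rho(\omega')$, where $\omega,\omega'$ are the frequencies adjacent to the vertex.

Use $(\hat p,\nu)$ as coordinates. For almost every fixed $k$ and $\hat p$, with $\varrho=c_{i'}(\hat p)/c_{j'}(\hat p)$,
\[
\nu'=\frac{\omega_i(k)-\varrho\,\omega_j(k)}{\eps}-\varrho\nu+\eta\cdot(v_i(k)-v_{i'}(\hat p))+O(\eps).
\]
If $\omega_i(k)\ne\varrho\,\omega_j(k)$, the two square integrable factors $\hat\one$ move apart and the $\nu$ integral tends to zero. Otherwise it converges by dominated convergence. The $\nu$ integral is bounded uniformly in $\hat p$, so the whole expression converges.

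If $b$ is block diagonal, only $i'=j'$ survives. Then $\varrho=1$, which forces $i=j$, and $m_\eps\to\omega_i(k)^2\rho(\omega_i(k))^4$. Moreover
\[
\int\hat\one_I(c-\nu)\hat\one_{I'}(\nu)\,d\nu=2\pi\int_{I\cap I'}e^{itc}dt,\qquad c=\eta\cdot(v_i(k)-v_{i'}(\hat p)).
\]
So the limiting symbol is $\int_{I\cap I'}\theta_t\sigma'\theta_{-t}(e^{i\eta\cdot x}b)\,dt$. This is the Wick rule, and (b) follows.

\emph{Step 5: exponentials.} Applying (b) to powers of $X_j$ shows that $\limsup_\eps\|X_j+h\Lambda'\|_p\le C$, with $C$ independent of $p\ge2$. The remainder of order $n$ in the Taylor series of $e^{\pm i(X_j+h\Lambda')}$ has $\|\cdot\|_p$ norm at most $\|X_j+h\Lambda'\|_{np}^n/n!$. Write each Taylor polynomial as the unitary exponential minus this remainder. By H\"older's inequality, replacing all exponentials in $w$ by their Taylor polynomials causes an error that vanishes in $\|\cdot\|_2$ when $\eps\to0$ and then $n\to\infty$. The Taylor series of the $\sw_j$ converge in norm. Both claims now follow from (\ref{vec}) and $\|\Em Z\|_2\le\|Z\|_2$.
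\end{proof}

\section{Refocusing of Classical Waves}\label{sec:ref}

We prove Theorems \ref{th1} and \ref{th2} together, with $u^{(0)}=u^B$.

\subsection{Back-Propagated Signal}

We first assume that $\chi$, $\Gamma$ and $\mu$ are trigonometric polynomials and that $\hat S$ is bounded and supported in a band. Then $M_\eps$ and $\mu$ are slow operators with symbols. By (\ref{band}), all the fields that occur in $u^{(n)}$ are within $O(\lambda)$ of fields supported in a single band $\mathcal A$. The operator $\one_{|\xi|<r}\one_{\mathcal A}$ is compact. It is therefore enough to prove mean square convergence of $\langle\phi,u^{(n)}\rangle$ for $\hat\phi$ bounded and compactly supported.

Let $\tilde U=e^{-iT_\eps H}W$. Replace each $U(T_\eps)$ in $u^{(n)}$ by $\tilde U$ and each $U(-T_\eps)$ by $\tilde U^*$, starting from the left and noting that
\[
U(-T_\eps)-\tilde U^*=\tilde U^*\big(\tilde U-U(T_\eps)\big)U(-T_\eps).
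\]
Each error term contains $U(T_\eps)-\tilde U$ applied to an exact field, so $\one_{\mathcal A}$ may be inserted after it. By Proposition \ref{prod} and (\ref{vec}), the total error vanishes in mean square when $\eps\to0$ and then $N\to\infty$. Thus $B_\eps$ may be replaced by $W^*M_\eps(T_\eps)W$, where $M_\eps(T_\eps)=e^{iT_\eps H}M_\eps e^{-iT_\eps H}$ is again a slow operator. Proposition \ref{mom}(a) now gives $u^{(n)}-\Em u^{(n)}\Rightarrow0$ for every $\Gamma$.

It remains to compute the mean. If $M_\eta$ are the coefficients of the symbol of $M_\eps$, those of $M_\eps(T_\eps)$ are, almost everywhere,
\[
\sum_{i,j}e^{iT(\omega_i(k)-\omega_j(k))/\eps}\,e^{iT\eta\cdot v_i(k)}\,\Pi_iM_\eta\Pi_j+o(1).
\]
The terms with $i=j$, together with the $o(1)$, form a slow operator with symbol $\theta_T\beta$. The other terms vanish when $\Gamma=\Gamma_0$. In general they have the form $e_\eta r^\eps$, where $r^\eps\to0$ weak-$*$ in $L^\infty$ by the Riemann--Lebesgue lemma along rays. With $c=\hat S\hat\phi^*$, cyclicity of the trace gives
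\[
\Em\langle\phi,W^*e_\eta r^\eps WS\rangle=\tau\big(r^\eps\,\Em[Wc\,(W^\eta)^*]\big)+o(1).
\]
The multiplier $\Em[Wc\,(W^\eta)^*]$ is bounded and supported in a fixed compact set. It converges in $L^1$ by Proposition \ref{mom}(b). So the terms with $i\neq j$ do not contribute to $u^B$.

We conclude that, for $n=0$ and any $\Gamma$, or for any $n$ and $\Gamma=\Gamma_0$, the limit at fixed $N$ is the action on $S$ of the multiplier
\begin{equation}\label{FN}
\hat F_n^N=E\big[\mathsf b(\mu\mathsf b)^n\big](0,\cdot),\qquad\mathsf b=\sw^*(\theta_T\beta)\sw .
\end{equation}
Since $\sw$ is unitary, $|\hat F_n^N|\le\|\beta\|_\infty^{n+1}\|\mu\|_\infty^n$.

\subsection{Nonlinear Transport Equation}

We now let $N\to\infty$ in (\ref{FN}). Carry the two arrays to the intermediate time $jh$ by setting
\[
\alpha_j=\sw_j\cdots\sw_1(z\mu)\sw_1^*\cdots\sw_j^*,\qquad\beta_j=\sw_{j+1}^*\cdots\sw_N^*(\theta_T\beta)\sw_N\cdots\sw_{j+1}.
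\]
For $|z|\,\|\mu\|_\infty\|\beta\|_\infty\le1/2$ define
\[
\mathcal P(\alpha,b)=\begin{pmatrix}1\\ b\end{pmatrix}(1-\alpha b)^{-1}\begin{pmatrix}1&-\alpha\end{pmatrix},\qquad\mathcal P_j=\mathcal P(\alpha_j,\beta_j),\qquad P_j=E\mathcal P_j .
\]
Then $(P_0)_{21}(0,\cdot)=\sum_nz^n\hat F_n^N$. Since $\alpha_0=z\mu$ and $\beta_N=\theta_T\beta$ belong to $\mathcal C$, the matrices $P_0$ and $P_N$ satisfy (\ref{bc}) exactly, with $\theta_T\beta$ in place of $\beta$.

Fix $j$ and write $\sms=\sms_j$. The matrix $\mathcal P'=\mathcal P(\alpha_{j-1},\beta_j)$ does not involve $\sms$. A variation $\delta b$ changes $\mathcal P$, to first order, by
\[
(1-\mathcal P)\begin{pmatrix}0\\ \delta b\end{pmatrix}(1-\alpha b)^{-1}\begin{pmatrix}1&-\alpha\end{pmatrix}.
\]
We have $\beta_{j-1}=\beta_j+i[\sms,\beta_j]+O(h)$ and $(1-\mathcal P)\binom1b=0$. Therefore
\[
\mathcal P_{j-1}=\mathcal P'+i(1-\mathcal P')\sms\mathcal P'+O(h).
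\]
Inserting this in $\mathcal P_j=\sw_j\mathcal P_{j-1}\sw_j^*$ gives
\begin{equation}\label{step}
\mathcal P_j-\mathcal P_{j-1}=-i[\sms+h\Lambda',\mathcal P']+[\sms,(1-\mathcal P')\sms\mathcal P']-\tfrac12[\sms,[\sms,\mathcal P']]+O(h^{3/2}).
\end{equation}

If $Z,Z',Z''$ do not involve $\sms$, the Wick rule gives
\[
E[Z\sms Z']=0,\qquad E[Z\sms Z'\sms Z'']=E[Z\,\sigma_j(EZ')\,Z''].
\]
Put $P'=E\mathcal P'$ and $\Sigma_j=\sigma_j1$. The second and third terms on the right of (\ref{step}) have expectations
\[
(\Sigma_j-\sigma_jP')P'-(1-P')\,\sigma_jP'\qquad\text{and}\qquad\sigma_jP'-\tfrac12(\Sigma_jP'+P'\Sigma_j).
\]
Their sum is $-[\sigma_jP'-\frac12\Sigma_j,P']$. Since $P'=P_{j-1}+O(h)$, we obtain
\begin{equation}\label{scheme}
P_j-P_{j-1}=-ih[\Lambda',P_{j-1}]-\big[\sigma_jP_{j-1}-\tfrac12\Sigma_j,\;P_{j-1}\big]+O(h^{3/2}).
\end{equation}
The error is uniform in $z$. By Cauchy's estimates, (\ref{scheme}) holds for each Taylor coefficient.

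Let $P$ be the series solution of (\ref{eil})--(\ref{bc}) with $\sigma',\Lambda'$ in place of $\sigma,\Lambda$. The coefficients of $\theta_tP(t)$ are Lipschitz in $t$. At the times $t=jh$ they satisfy the same scheme with error $O(h^2)$, and the same boundary conditions as $P_j$.

At order zero, all entries of $P_j$ except $(2,1)$ agree exactly with those of $P^{(0)}$. The $(2,1)$ entry obeys a linear backward recursion. At higher orders we use the triangular structure described after (\ref{bc}). Applying the discrete Gronwall inequality entry by entry, and by induction on $n$, we get
\[
\max_j\big\|P_j^{(n)}-\theta_{jh}P^{(n)}(jh)\big\|\le C_nh^{1/2}.
\]
The equations do not couple different frequencies. Also $\sigma'=\sigma$ and $\Lambda'=\Lambda$ at every frequency present in $\mathcal A$. Hence $\hat F_n^N\to\hat F_n$ on $\mathcal A$, with $\hat F_0=\hat F$. This proves both theorems, and the bound on $\hat F_n$, for the data considered so far.

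\subsection{General Sources and Arrays}

The operators $B_\eps(\mu B_\eps)^n$ and the multipliers $\hat F_n$ are uniformly bounded. So the results extend by density to all $S\in L^2$.

Now let $\chi,\Gamma,\mu$ be bounded and continuous. We may approximate $S$ in $L^2$, and $f$ in total variation, so that both have compact support. By finite speed of propagation, $u^{(n)}$ and $\hat F_n$ then depend only on the values of $\chi,\Gamma,\mu$ in a fixed ball. On this ball we approximate them uniformly by trigonometric polynomials with no larger supremum norms. The signal $u^{(n)}$ is continuous under all these approximations, uniformly in $\eps$. The multipliers converge boundedly and almost everywhere, by Gronwall's inequality on each compact set of frequencies. This completes the proofs of Theorems \ref{th1} and \ref{th2}.

In Corollary \ref{cor}, the operator $\mathcal T_\eps$ is self-adjoint for the energy inner product, with spectrum in the stated interval. Moreover $\mathcal T_\eps^{n+1}=\chi_0B_\eps(\mu B_\eps)^n\chi_0$, and $\chi_0(x_0+\eps\xi)\to\chi_0(x_0)$ locally uniformly. So Theorem \ref{th2} gives the limit for polynomial $\Psi$. A polynomial that is nonnegative on the interval has a nonnegative limiting multiplier. The Riesz representation theorem then provides $\mathsf m_k$, and the Weierstrass theorem extends the convergence to continuous $\Psi$.

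\section{Conclusions}

For classical waves in a weakly random medium, the back-propagated signal converges near the source to a deterministic convolution. Its kernel solves the matrix transport equation (\ref{rte}), as predicted in \cite{BR}, and no average over the medium or the source position is needed. The same is true after any number of repetitions of the experiment, with kernels generated by (\ref{eil})--(\ref{bc}). Both facts follow from the description of the propagator by an operator-valued semicircular system.

The argument gives no rate in $\eps$, and it assumes a constant background and continuous array profiles. The time $T$ is arbitrary but fixed. The diffusion formulas of \cite{BR} are therefore justified only as approximations of (\ref{rte}) made after the limit $\eps\to0$.

\section*{Appendix}

We prove the property of the slowness surface used in Proposition \ref{mom}.

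\begin{lemma}\label{geo}
The set $\mathcal Z$ meets every line in a finite set. There is a finite union $\mathcal E$ of lines through the origin such that $\omega\mathcal Z\cap(\omega'\mathcal Z+q)$ has zero $(d-1)$-dimensional measure whenever $\omega\omega'\ne0$ and $q\notin\mathcal E$.
\end{lemma}

\begin{proof}
By (A1), $\mathcal Z$ is compact. So the real polynomial $\det(1-L(p))$ cannot vanish identically on a line, which gives the first claim.

Let $\mathcal Z_\alpha$ be the real zero sets of its irreducible real factors. Since $d\ge2$, we may discard those with at most one point. The common real zeros of two coprime polynomials form a set of dimension at most $d-2$ \cite{BCR}. If the intersection has positive measure, then two of the rescaled and translated factors must be proportional. Hence $\omega\mathcal Z_\alpha=\omega'\mathcal Z_{\alpha'}+q$ for some $\alpha,\alpha'$.

Comparing diameters shows that $\alpha$ and $\alpha'$ determine $|\omega'/\omega|$. For each of the two possible ratios $\omega'/\omega$, the vector $q/\omega$ is then determined, because no nonzero translation preserves a nonempty compact set. We take for $\mathcal E$ lines through the origin containing these finitely many vectors.
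\end{proof}

\end{document}
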